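\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Nb}{\mathrm{N}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\poly}{\mathrm{poly}(n)}

\newtheorem{thmintro}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Unimodular lattices of arbitrary rank:\\ a classification in polynomial time per class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chenevier and Ta\"ibi classified the unimodular Euclidean lattices of rank $29$,
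using an induction on the rank and an invariant that happens to separate them.
We give an inductive classification procedure that works in every rank $n$,
and prove that its expected cost per isometry class is polynomial in $n$.
This is optimal up to the degree of the polynomial. The procedure is randomized,
but its output is always correct, and its analysis uses no unproved hypothesis.
\end{abstract}

\section{Introduction}

\subsection{The classification problem in arbitrary rank}

For $n\geq 1$, let $\X_n$ be the finite set of isometry classes of positive definite
unimodular lattices of rank $n$. The odd lattices form one genus. The even ones,
which exist when $8$ divides $n$, form another. To classify these lattices is to
write down exactly one Gram matrix for each class.

The cases $n\leq 25$ are due to Mordell, Ko, Witt, Kneser, Niemeier, Conway--Sloane
and Borcherds (see \cite{splag}). Chenevier \cite{che} treated $n=26,27$, and
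Allombert and Chenevier \cite{ac} treated $n=28$. The current record is the main theorem
of Chenevier and Ta\"ibi \cite{ct}. It lists $\X_{29}$ and states that its elements are
separated by an invariant ${\rm BV}$, built from the vectors of norm at most $3$.

\begin{center}
\begin{tabular}{c|cccccc}
$n$ & $24$ & $25$ & $26$ & $27$ & $28$ & $29$\\ \hline
$|\X_n|$ & $297$ & $665$ & $2\,566$ & $17\,059$ & $374\,062$ & $38\,966\,352$
\end{tabular}
\end{center}

The proof in \cite{ct} does not extend to all ranks, for two reasons. First, its inductive
step produces only lattices with two orthogonal roots, and these have a vanishing share of
the mass as $n$ grows \cite{bannai}. Second, it removes repetitions by means of ${\rm BV}$,
which separates $\X_n$ for no $n\geq 32$. Indeed, there are many even unimodular lattices
$U$ of rank $32$ with no roots \cite{king}, and the lattices $U\perp\Z^{n-32}$ all have
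the same vectors of norm at most $3$.

Kneser's neighbor method \cite{kneser} does work in every rank, but it examines
exponentially many neighbors of each class. Assaf, Chen, Garg and Wang \cite[\S 1.2]{acgw}
single out this step as the bottleneck in the tabulation of definite lattices.
Each neighbor must moreover be compared with the lattices already found.
Haviv and Regev \cite{hr} test isometry in time $n^{O(n)}$, and this was recently
improved to $n^{n+o(n)}$ in \cite{ajll}; for canonical forms see \cite{dhvw,bh}.
We know of no earlier method with a subexponential cost per class.

\begin{thmintro}\label{thm:main}
There are an absolute constant $c$ and a randomized algorithm with the following property.
Given $n\geq 1$ and a genus $\G\subset\X_n$, it returns exactly one Gram matrix for each
class in $\G$, together with the order of its isometry group. The output is always
correct, and the expected running time is $O(n^c\,|\G|)$.

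In particular, $\X_n$ can be listed, and $|\X_n|$ determined exactly, in expected time
$O(n^c\,|\X_n|)$.
\end{thmintro}

Writing the output already takes time $\gg n^2|\G|$, so only the value of $c$ could be
improved in this bound. By comparison, no polynomial time algorithm is known for the
minimum of a single unimodular lattice, or for testing whether two of them are isometric.
The theorem is possible because such computations can be shared among many classes.

\subsection{The method}

We first show that every $L$ in $\X_n$ has a nonzero vector whose norm is a square of size
$O(n)$ (Proposition~\ref{prop:square}). This gives an induction from $\X_{n-1}$ to $\X_n$
in the spirit of \cite[\S 3]{ct}, but with no assumption on roots. It costs $2^{O(n)}$ per
class. We can afford this in all ranks below $n$, and for sufficiently rare lattices
of rank $n$.

We then fix a large prime $p$, independent of $n$. The lattices of minimum at most $2n/p^2$
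are sufficiently rare, and every other lattice $L$ has some of them as $p$-neighbors.
We call these the \emph{parents} of $L$. Listing all neighbors of all possible parents
would produce a typical class exponentially often. We therefore keep only a random set
of parents, so sparse that a class is produced polynomially often on average.

It remains to recognize the repetitions. When two parents of $L$ satisfy a congruence
modulo $p^2$, they have a common neighbor $G$ with two independent short vectors.
Such $G$ are so rare that we can tabulate all their neighbors, and the repetitions
can be read from these tables. A test of linear algebra over $\Z/p$ certifies that no
repetition has been missed. The mass formula then certifies completeness, as in \cite{ct}.

Several ingredients are borrowed. Section~\ref{sect:cong} combines the rank argument of
Frankl--Wilson \cite{fw} and Croot--Lev--Pach \cite{clp} with Blichfeldt's averaging over
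translates. The linear algebra test is a linearization in the style of Arora and Ge \cite{ag}.
Proposition~\ref{prop:large} is an auxiliary estimate of the kind initiated by Bannai
\cite{bannai}; Wang and Yi \cite{wy} obtained precise class number asymptotics for even
lattices from related estimates.

\subsection{Limitations and perspectives}

Theorem~\ref{thm:main} concerns the growth of the cost with $n$. Our exponent $c$ is very
large, and the algorithm has not been implemented. We do not obtain the value of
$|\X_{30}|$, and we do not decide whether ${\rm BV}$ separates $\X_{30}$ or $\X_{31}$.
Randomness enters only in step (A1) of \S\ref{subsect:algo}. We do not know whether a
deterministic algorithm can meet the same bound.

\section{Preliminaries on lattices}

\subsection{Notation and conventions}

A \emph{lattice} is a free $\Z$-module $L$ of finite rank with a positive definite
$\Z$-valued symmetric bilinear form $x\cdot y$. The \emph{norm} of $x$ is $x\cdot x$, and
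$\min L$ is the least norm of a nonzero vector. We write $L^\sharp$ for the dual and
$\Or(L)$ for the isometry group. By Minkowski's bound, $|\Or(L)|\leq n^{O(n)}$ if $L$ has
rank at most $n$. We set
\[
\theta_L(y)=\sum_{x\in L}e^{-\pi y\,x\cdot x},\qquad
\lambda(\mu)=\Big(\frac{2\pi e\mu}{n}\Big)^{n/2}.
\]

We shall fix two absolute constants $a$ and $p$. The constants implied by $O(\cdot)$ in the
proofs do not depend on them, whereas $\poly$ denotes a power of $n$ whose exponent may.
We always assume $n$ large in terms of all fixed constants, so that for instance
$\poly\leq 2^n$. Reduction theory handles the finitely many other ranks.

\subsection{Neighbors}

Let $p$ be an odd prime. Two unimodular lattices of rank $n$ in the same space are
\emph{neighbors} if their intersection has index $p$ in both. They then lie in the same genus.
We recall the following facts \cite{kneser}, \cite[\S 3.1]{cl}. The neighbors of $L$ are the lattices
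\[
\Nb_v(L)=\{x\in L\mid x\cdot v\equiv 0\bmod p\}+\Z\,v/p,
\qquad v\in L\smallsetminus pL,\quad p^2\mid v\cdot v.
\]
We have $\Nb_u(L)=\Nb_v(L)$ if and only if $u$ and $v$ span the same line in $L/pL$.
So there are fewer than $p^n$ neighbors, and they can be listed in time $p^n\poly$.
If $L'$ is a neighbor of $L$ and $x\in L'\smallsetminus L$, then $L'=\Nb_{px}(L)$.

\begin{lemma}\label{lem:nb}
{\rm (i)} If $P\neq P'$ are neighbors of $G$, every common neighbor of $P$ and $P'$ lies
between $P\cap P'$ and its dual, and $\det(P\cap P')=p^4$. The number of common neighbors
is thus bounded in terms of $p$.

{\rm (ii)} Let $u,v\in L$ be independent modulo $p$, with $u\cdot u$, $u\cdot v$ and $v\cdot v$
divisible by $p^2$. Then $\Nb_u(L)$ and $\Nb_v(L)$ have a common neighbor containing $u/p$ and $v/p$.
\end{lemma}

\begin{proof}
(i) An element of $P\cap P'$ outside $G$ would force $P=P'$. So $P\cap P'$ is the intersection
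of two distinct subgroups of index $p$ in $G$, and has covolume $p^2$. If $L$ is a common neighbor,
then $L\cap P\cap P'$ has index at most $p^2$ in $L$, and therefore equals $P\cap P'$.

(ii) Let $M$ be the set of $x\in L$ with $x\cdot u\equiv x\cdot v\equiv 0\bmod p$, and let
$G=M+\Z u/p+\Z v/p$. Then $G$ is integral and $M$ has index $p^2$ in both $L$ and $G$, so $G$ is
unimodular. The subgroup $M+\Z v/p$ has index $p$ in both $G$ and $\Nb_v(L)$, and
$u/p\notin\Nb_v(L)$. Hence $G$ is a neighbor of $\Nb_v(L)$, and likewise of $\Nb_u(L)$.
\end{proof}

\subsection{Counting short vectors}

\begin{lemma}\label{lem:count}
Let $K$ be a lattice of rank $s\leq n$, and let $C\geq 1$.

{\rm (i)} We have $\theta_K(y)\leq 2^sy^{-s/2}$ for $0<y\leq 1$.

{\rm (ii)} The number of vectors of norm at most $Cn$ is at most $2^{O(n)}C^{s/2}$ in $K$,
and at most $2^{O(n)}C^{s/2}\sqrt{\det K}$ in $K^\sharp$.
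\end{lemma}

\begin{proof}
We may assume $s\geq 1$. By Regev and Stephens-Davidowitz \cite[Thm.~1.1]{rs}, $K$ has at most
$2\binom{s+2k-2}{2k-1}$ vectors of norm $k\geq 1$. With $z=e^{-\pi/2}$, this gives
$\theta_K(1)\leq 1+2z(1-z)^{-s}\leq 2^s$. By Poisson summation,
$y^{s/2}\theta_K(y)=(\det K)^{-1/2}\theta_{K^\sharp}(1/y)$ increases with $y$, which proves (i).
For $y\leq 1$ we also get
\[
\theta_{K^\sharp}(y)=\sqrt{\det K}\,y^{-s/2}\,\theta_K(1/y)\leq 2^sy^{-s/2}\sqrt{\det K}.
\]
For (ii), take $y=1/C$. Each vector to be counted then contributes at least $e^{-\pi n}$.
\end{proof}

\subsection{Masses and Siegel's formula}

The \emph{mass} of a set of classes is the sum of $1/|\Or(L)|$ over that set.
Let $\mass_n$ be the mass of $\X_n$, and $\mass(\G)$ that of a genus $\G\subset\X_n$.
The Minkowski--Siegel formula \cite[Ch.~16]{splag}, \cite{csmass} expresses $\mass(\G)$
through Bernoulli and Euler numbers, so $\mass(\G)$ can be computed in time $\poly$.
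It also shows that $\mass(\G)$ equals $\prod_{j=1}^n\pi^{-j/2}\Gamma(j/2)$ up to a
factor whose logarithm is $O(n)$. Writing $2^{O(n)}$ for such factors, we have
\begin{equation}\label{eq:mass}
\mass(\G)=2^{O(n)}\,\mass_n,\qquad \mass_n=2^{O(n)}\,n^{n/2}\,\mass_{n-1}.
\end{equation}
For $1\leq k\leq n/8$ we set
\begin{equation}\label{eq:omega}
\omega_k=\prod_{j=0}^{k-1}\frac{\pi^{(n-j)/2}}{\Gamma((n-j)/2)}
=2^{O(nk)}\,n^{-kn/2+k(k-1)/4}.
\end{equation}

\begin{lemma}\label{lem:siegel}
Let $T$ be a positive definite integral matrix of size $k\leq n/8$. The classes of $\G$
containing $k$ vectors with Gram matrix $T$ have mass at most
\[2^{k+1}\,\omega_k\,(\det T)^{(n-k-1)/2}\,\mass(\G).\]
\end{lemma}

\begin{proof}
By Siegel's theorem \cite{siegel}, the mass-weighted mean over $\G$ of the number of such
$k$-tuples is $\omega_k(\det T)^{(n-k-1)/2}\prod_\ell\alpha_\ell$. Here $\ell$ runs over the primes,
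and $\alpha_\ell$ is the limit as $j\to\infty$ of $\ell^{jk(k+1)/2}$ times the proportion of
tuples in $(L/\ell^jL)^k$ with Gram matrix $T\bmod\ell^j$, for any $L$ in $\G$.

Fourier expansion gives $\alpha_\ell\leq\sum_q|\gamma(q)|$. In this sum $q=(q_{ij})_{i\leq j}$ has
entries in $\Z[1/\ell]/\Z$, and $\gamma(q)$ is the mean of
$\exp(2\pi\sqrt{-1}\sum_{i\leq j}q_{ij}\,x_i\cdot x_j)$ over $x\in L^k$.
Let $B$ be the symmetric matrix with $B_{ii}=2q_{ii}$ and $B_{ij}=q_{ij}$ for $i<j$, and let
$\nu(B)$ be the order of the subgroup of $(\Q/\Z)^k$ generated by its columns.
As $L$ is unimodular, squaring the Gauss sum bounds $|\gamma(q)|^2$ by the proportion of
$x\in L^k$ with $Bx\in L^k$. This proportion is $\nu(B)^{-n}$.

There are at most $\ell^{jk}$ subgroups of order $\ell^j$ in $(\Q/\Z)^k$, hence at most
$\ell^{2jk}$ matrices $B$ with $\nu(B)=\ell^j$. Each $B$ comes from one $q$ if $\ell$ is odd,
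and from $2^k$ if $\ell=2$. Thus $\prod_\ell\alpha_\ell\leq 2^k\zeta(n/2-2k)\leq 2^{k+1}$.
\end{proof}

The cases $k=1,2$ and Stirling's formula give:

\begin{cor}\label{cor:short}
Let $1\leq\mu,\mu'\leq n$. The classes of $\G$ having a vector of norm $\mu$ have mass at most
$n^{O(1)}\lambda(\mu)\,\mass(\G)$. Those having two linearly independent vectors of norms $\mu$
and $\mu'$ have mass at most $n^{O(1)}\lambda(\mu)\lambda(\mu')\,\mass(\G)$.
\end{cor}

\subsection{Algorithmic conventions}

We count bit operations on a random access machine. Each stored representative of a class
comes with an LLL-reduced basis. Other lattices in its ambient space are stored in Hermite
normal form, and their bases are LLL-reduced before use. All the lattices and isometries
below then have size $\poly$. Our tables have $n^{O(n^2)}$ entries and are kept in balanced
trees, so one access costs $\poly$.

The vectors of a lattice of rank at most $n$ in a given ball can be listed deterministically
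in time $2^{O(n)}$ times their number \cite{mv,dpv}. By Lemma~\ref{lem:count}, listing all
vectors of norm $O(n)$ therefore costs $2^{O(n)}$.

\section{Unimodular lattices having a large isometry group}

The next proposition will convert our bounds on masses into bounds on numbers of classes.

\begin{prop}\label{prop:large}
For every $A>0$ there is an $a>0$ such that, for large $n$, at most $n^{-An}\mass_n$ classes
$L$ in $\X_n$ satisfy $|\Or(L)|>n^a$.
\end{prop}

\begin{proof}
For $g\in\Or(L)$, let $s(g)$ be the smaller of the ranks of $g-1$ and $g+1$. Fix an integer $s_0$,
and suppose first that $s(g)\leq s_0$ for all $g$. Then the set $S$ of traces of the elements
$g\neq 1$ has at most $4s_0+1$ members. The virtual character $\prod_{c\in S}({\rm tr}-c)$
vanishes outside the identity, so $|\Or(L)|$ divides the positive integer
$\prod_{c\in S}(n-c)\leq(2n)^{4s_0+1}$.

By Minkowski's bound, it now suffices to show that the classes having an isometry with $s(g)>s_0$
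have mass at most $n^{-s_0n/4}\mass_n$, and then to take $s_0$ large.
Let $0<\varepsilon\leq 1/8$ be a small absolute constant. Put $s=s(g)$ and $V=L\otimes\Q$.

\smallskip
\emph{Case $s_0<s\leq\varepsilon n$.} Changing the sign of $g$, we may assume that
$K=L\cap(g-1)V$ has rank $s$. The orthogonal projection of $L$ to $K\otimes\Q$ is $K^\sharp$,
so $(g-1)K^\sharp=(g-1)L\subset K$. Hence
\[
\det K=[K^\sharp:K]\leq[K^\sharp:(g-1)K^\sharp]\leq 2^s.
\]
By \cite{lls}, $K$ has a basis whose norms have product at most $s^{2s}\det K$.
By the Cauchy--Schwarz inequality, there are $n^{O(s^2)}$ possible Gram matrices for this basis.
Lemma~\ref{lem:siegel} and \eqref{eq:omega} bound the mass of the classes in question by
$n^{O(s^2)}2^{O(sn)}n^{-sn/2}\mass_n$. We fix $\varepsilon$ so small that this is at most
$n^{-sn/4}\mass_n$ for large $n$.

\smallskip
\emph{Case $s>\varepsilon n$.} Let $W\subset V$ be spanned by the vectors of $L$ of norm at most $Cn$.
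The corresponding ball has volume at least $(4C)^{n/2}$, so by van der Corput's form of
Minkowski's theorem it contains at least $C^{n/2}$ points of $L$. By Lemma~\ref{lem:count} it
contains at most $2^{O(n)}C^{(\dim W)/2}$. We fix $C$ so large that this forces
${\rm codim}\,W\leq\varepsilon n/2$.

Set $k=\lfloor\varepsilon n/4\rfloor$. We claim that there are $v_1,\dots,v_k\in L$ of norm at most
$4Cn$ such that the $2k$ vectors $v_i,gv_i$ are independent. Suppose that $j<k$ of the $v_i$ have been
chosen, and let $\sigma$ be the quotient map of $V$ by the span of the $v_i,gv_i$ with $i\leq j$.
Take a basis of $W$ made of vectors of $L$ of norm at most $Cn$. If no basis vector and no sum of two
of them can serve as $v_{j+1}$, the quadratic map $v\mapsto\sigma(v)\wedge\sigma(gv)$ vanishes on $W$.
Since $\sigma$ has rank at least $2$ on $W$, we get $\sigma g=c\,\sigma$ on $W$ for some $c\in\Q$.
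Then $g-c$ has rank at most $2j+\varepsilon n/2<\varepsilon n$. So $c=\pm 1$, which contradicts
$s>\varepsilon n$. This proves the claim.

The Gram matrix $T$ of $v_1,\dots,v_k,gv_1,\dots,gv_k$ has two equal diagonal blocks.
Let $K_i$ be generated by $v_1,\dots,v_i$, so that $\det K_i\leq(4Cn)^i$. The products of a vector of $L$
with $v_1,\dots,v_i$ are determined by its projection, which lies in $K_i^\sharp$. For vectors of norm
at most $4Cn$, Lemma~\ref{lem:count} leaves $2^{O(n)}n^{i/2}$ possibilities. Filling in $T$ row by row,
we find at most $2^{O(n^2)}n^{k^2/4}$ choices for the diagonal block, and then
$2^{O(n^2)}n^{k^2/2}$ for the off-diagonal block.

We have $\det T\leq(4Cn)^{2k}$. By Lemma~\ref{lem:siegel} and \eqref{eq:omega}, each $T$ accounts for
mass at most $2^{O(n^2)}n^{-k^2}\mass_n$. The total mass in this case is thus at most
$2^{O(n^2)}n^{-k^2/4}\mass_n$. Adding this to the sum over $s>s_0$ from the first case gives the required bound.
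\end{proof}

\section{Short vectors satisfying congruences}\label{sect:cong}

Let $\ell$ be a prime and $K$ a lattice of rank $s$. The polynomials of degree at most $d$ on $K\otimes\Q$
that take integer values on $K$ form a free $\Z$-module of rank $\binom{s+d}{d}$. A basis consists of
products of binomial coefficients in the coordinates. Let ${\rm E}_d(K,\ell)$ be the space of functions
$K\to\Z/\ell$ obtained by reducing these polynomials modulo $\ell$.

For $Q$ a power of $\ell$, set $f_Q(z)=\binom{z-1}{Q-1}$. For $z\in\Z$ we have
\begin{equation}\label{eq:f}
f_Q(z)\not\equiv 0\bmod\ell\iff Q\mid z.
\end{equation}
This follows from the identities $zf_Q(z)=Q\binom{z}{Q}$ and $f_Q(z)=\prod_{j=1}^{Q-1}(z/j-1)$.

\begin{lemma}\label{lem:rank}
{\rm (i)} Let $H\in{\rm E}_d(K,\ell)$ with $H(0)\neq 0$. Any sequence $(x_i)$ of more than $\binom{s+d}{d}$
elements of $K$ satisfies $H(x_i-x_j)\neq 0$ for some $i\neq j$.

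{\rm (ii)} Any sequence $(x_i)$ of more than $\binom{s+Q}{Q}$ elements of $K$ with norms divisible by $Q$
satisfies $Q\mid x_i\cdot x_j$ for some $i\neq j$.
\end{lemma}

\begin{proof}
Otherwise the functions $x\mapsto H(x-x_i)$, respectively $x\mapsto f_Q(x\cdot x_i)$, would be
linearly independent over $\Z/\ell$, as one sees by evaluating them at the $x_j$.
They lie in ${\rm E}_d(K,\ell)$, respectively ${\rm E}_Q(K,\ell)$, whose dimension is too small.
\end{proof}

\begin{prop}\label{prop:square}
There is an absolute constant $C_0\geq 1$ such that every lattice of rank $r\geq 4$ and determinant at
most $2^r$ has a primitive vector whose norm is a square and is at most $C_0r$.
\end{prop}

\begin{proof}
Let $Q$ be the power of $4$ with $r\leq Q<4r$. Consider a lattice $K$ of rank $s$, with $r-3\leq s\leq r$,
and of determinant at most $b^r$. A ball of diameter $\sqrt{b'r}$ in $K\otimes\R$ has volume at least
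$b'^{\,s/2}\geq b'^{\,r/8}$ for $b'\geq 1$. If $b'$ is large enough in terms of $b$, Blichfeldt's principle shows that some such
ball contains more than $2^{9r}\geq\binom{s+2Q}{2Q}$ points of $K$. Apply Lemma~\ref{lem:rank}~(i) with
$\ell=2$ and $H(x)=f_Q(x\cdot x)$. We obtain a nonzero $u\in K$ with $Q\mid u\cdot u$ and $u\cdot u\leq b'r$.
Its orthogonal complement in $K$ has determinant at most $(u\cdot u)\det K\leq(2bb')^r$.

Doing this four times, we find pairwise orthogonal vectors $u_1,\dots,u_4$ of the given lattice with norms
$Qt_1,\dots,Qt_4$, where the $t_i$ are positive integers bounded by an absolute constant.
By Meyer's theorem, the equation $t_1z_1^2+\dots+t_4z_4^2=z_5^2$ has a nonzero integer solution.
We may take this solution bounded, as only finitely many equations occur. The vector $\sum_{i\leq 4} z_iu_i$
is nonzero and has norm $Qz_5^2=O(r)$, a square. The primitive vectors on its line also have square norm.
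\end{proof}

\begin{prop}\label{prop:many}
Fix $\ell$ and $d\geq 2$, and let $n$ be large. For every $L$ in $\X_n$ and every $H\in{\rm E}_d(L,\ell)$ with
$H(0)\neq 0$, there is an integer $0<\nu\leq 2n$ such that
\[
|\{u\in L\mid u\cdot u=\nu,\ H(u)\neq 0\}|\ \geq\ \frac{\lambda(\nu)}{4n^{2d+1}}.
\]
\end{prop}

\begin{proof}
Set $g(x)=e^{-\pi x\cdot x}$ and let $z\in L\otimes\R$. Draw $n^d>\binom{n+d}{d}$ independent points
$x_i$ of $z+L$, with probabilities proportional to $g$. By Lemma~\ref{lem:rank}~(i), we always have
$H(x_i-x_j)\neq 0$ for some $i\neq j$. So $H(x_1-x_2)\neq 0$ holds with probability at least $n^{-2d}$, that is,
\[
\sum_{u\in L,\ H(u)\neq 0}\ \sum_{x\in z+L}g(x)g(x-u)\ \geq\ n^{-2d}\Big(\sum_{x\in z+L}g(x)\Big)^2.
\]
Integrate over $z$ modulo $L$. Since $L$ has covolume $1$ and $g$ has integral $1$, the
Cauchy--Schwarz inequality gives
\[
\sum_{u\in L,\ H(u)\neq 0}2^{-n/2}e^{-\pi u\cdot u/2}\ \geq\ n^{-2d}.
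\]
The term $u=0$ is $2^{-n/2}$. By Lemma~\ref{lem:count}~(i), the terms with $u\cdot u>2n$ add up to at most
$2^{-n/2}e^{-\pi n/2}\theta_L(1/4)\leq 2^{-n/2}(4e^{-\pi/2})^n\leq 2^{-n/2}$.
Hence the vectors of some norm $0<\nu\leq 2n$ contribute at least $n^{-2d}/(4n)$.
Finally $2^{n/2}e^{\pi\nu/2}\geq\lambda(\nu)$, by the inequality $e^x\geq ex$ at $x=\pi\nu/n$.
\end{proof}

\section{An induction on the rank}\label{sect:ind}

From now on we fix a genus $\G\subset\X_n$ and write $\mass=\mass(\G)$. We call a cost \emph{negligible}
if it is $O(\mass)$. As $\mass\leq|\G|$, our goal is a total expected cost of $\poly\,\mass$.

\subsection{Reductions and extensions}

Let $L$ be unimodular of rank $r\geq 1$. Call $v\in L$ \emph{admissible} if it is primitive of norm $m^2\leq C_0r$,
for some integer $m\geq 1$. Such a vector exists by Proposition~\ref{prop:square}, or because $L\simeq\Z^r$ if $r<4$.
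For $K=L\cap v^\perp$, the group $K^\sharp/K$ is cyclic of order $m^2$. Its subgroup of order $m$ is isotropic,
so $K$ has a unique unimodular overlattice. We call it the \emph{reduction} $\Red_v(L)$. It has rank $r-1$.

Conversely, let $P$ be unimodular of rank $r-1$ and let $e$ have norm $1$. An \emph{extension} of $P$ is a unimodular
lattice $L$ of rank $r$ in $(P\otimes\Q)\perp\Q e$ such that $me$ is admissible in $L$ and $\Red_{me}(L)=P$, for some $m\geq 1$.
The lattice $K=L\cap e^\perp$ is then the kernel of a surjection $P\to\Z/m$, and $L=K+\Z me+\Z(x+e/m)$ for some
$x\in K^\sharp/K$. There are thus at most $\sum_{m^2\leq C_0r}m^{r+1}\leq 2^{O(r)}r^{r/2}$ extensions of $P$,
and they can be listed in time $2^{O(r)}r^{r/2}\poly$.

\subsection{Large classes may be ignored in the cost}\label{subsect:ignore}

A \emph{move} replaces a unimodular lattice by a reduction, an extension or a neighbor, within ranks at most $n$.
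On classes this is a symmetric relation, and each class is related to at most $n^{O(n)}$ others.

Every computation below is a loop over representatives of classes. The work generated by one representative
loops over isometry groups only for lattices at most three moves away. By Minkowski's bound, it costs
at most $n^{O(n)}$ whatever these groups are.

Given $A$, take $a$ as in Proposition~\ref{prop:large}, and call a class of rank at most $n$ \emph{large} if its
isometry group has order greater than $n^a$. Apply the proposition in each rank and use \eqref{eq:mass}:
there are at most $2n^{-An}\mass_n$ large classes. The representatives within three moves of a large class
therefore generate a total cost of at most $n^{-An+O(n)}\mass_n$. We fix $A$, hence $a$, so that this is negligible.

\emph{In all cost estimates we may thus assume that the isometry groups involved have order at most $n^a$.
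In particular, we may bound a number of classes by $n^a$ times their mass.}
Large classes are still processed, and the correctness proofs make no exception for them.

\subsection{Canonical representatives}

\begin{prop}\label{prop:can}
After a deterministic precomputation of negligible cost, we have a list of representatives of $\X_r$ for each $r<n$,
and a procedure ${\rm Can}$ with the following property. Given a unimodular lattice $L$ of rank at most $n$,
it returns a representative depending only on the class of $L$, and all isometries from $L$ onto it.
Its cost is at most $2^{O(n)}\max_v|\Or(\Red_v(L))|$.
\end{prop}

\begin{proof}
We proceed by induction on the rank, starting from the zero lattice. Assume we have representatives of $\X_{r-1}$
and their isometry groups. Assume also that we have a procedure ${\rm Id}_{r-1}$ that finds one isometry from any
unimodular lattice of rank $r-1$ onto its representative. Order the extensions of these representatives lexicographically.

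To compute ${\rm Can}(L)$ in rank $r$, list the admissible vectors $v$ of $L$. For each $v$, use ${\rm Id}_{r-1}$ and the
stored groups to find all isometries from $\Red_v(L)$ onto its representative $P$. Extend them by $v\mapsto me$,
where $v\cdot v=m^2$. Each of these maps sends $L$ onto an extension of $P$. Conversely, every isometry $\varphi$ from
$L$ onto an extension of a representative arises in this way, with $v=\varphi^{-1}(me)$. We return the first extension
obtained, with all isometries onto it.

If $r<n$, we apply ${\rm Can}$ to every extension of every representative of $\X_{r-1}$ and store the results.
This gives representatives of $\X_r$ and their groups. To compute ${\rm Id}_r(L)$, choose a \emph{single} admissible
vector $v$, apply ${\rm Id}_{r-1}$ to $\Red_v(L)$, and look up the resulting extension in the table.
As there is only one recursive call, ${\rm Id}_r$ costs $2^{O(n)}$. The bound for ${\rm Can}$ follows.

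By \S\ref{subsect:ignore}, the table in rank $r$ costs at most $2^{O(n)}r^{r/2}\mass_{r-1}$. By \eqref{eq:mass}, the sum
over $r<n$ is at most $2^{O(n)}\mass_{n-1}\leq 2^{O(n)}n^{-n/2}\mass$, which is negligible.
\end{proof}

\section{The classification in rank $n$}

Let $p$ be an odd prime, to be fixed in \S\ref{subsect:pre}, and set $t=2n/p^2$.

\subsection{Parents and squares}

Let $Y\subset\G$ be the set of classes of minimum at most $t$. Let $Z\subset Y$ consist of those with two linearly
independent vectors of norm at most $t$. If $P$ is in $Y\smallsetminus Z$, its vectors of norm at most $t$ are multiples
of a minimal vector $w_P$, unique up to sign.

Let $L$ be in $\G\smallsetminus Y$. A \emph{parent} of $L$ is a neighbor of $L$ whose class lies in $Y$.
A \emph{marking} of $L$ is a nonzero $v\in L$ with $v\cdot v\leq 2n$ and $p^2\mid v\cdot v$.
Since $\min L>t$, a marking $v$ is not in $pL$, and $\Nb_v(L)$ is a parent because it contains $v/p$.
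Conversely, a parent with minimal vector $w$ equals $\Nb_{pw}(L)$, and $pw$ is a marking.

\begin{definition}
A \emph{square} is a quadruple $(G,P,P',L)$ such that $P$ and $P'$ are in $Y\smallsetminus Z$, the lattices $G$ and $L$ are
common neighbors of $P$ and $P'$, and $w_P,w_{P'}$ are linearly independent elements of $G$.
It is \emph{degenerate} if $P\simeq P'$.

A class of $\G$ is \emph{irregular} if it lies in $Y$, or has a neighbor in $Z$, or is the class of the last member of a
degenerate square. The other classes are \emph{regular}.
\end{definition}

In any square, $G$ is in $Z$ and $P\neq P'$.

\begin{lemma}\label{lem:partner}
Let $L$ be regular, and let $u,v$ be markings with $p^2\mid u\cdot v$. If $u$ and $v$ are proportional, then
$\Nb_u(L)=\Nb_v(L)$. Otherwise there is a nondegenerate square $(G,\Nb_u(L),\Nb_v(L),L)$.
\end{lemma}

\begin{proof}
A marking is the product of a primitive marking by an integer prime to $p$. This proves the first assertion,
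and lets us assume $u$ and $v$ primitive. No parent of $L$ is in $Z$, as $L$ is regular. Since $p\Nb_u(L)\subset L$,
the vector $u/p$ is primitive in $\Nb_u(L)$, and so it is a minimal vector. The same holds for $v/p$ in $\Nb_v(L)$.

Suppose that $u$ and $v$ are not proportional. They are independent modulo $p$, since otherwise $\Nb_u(L)=\Nb_v(L)$ would be
in $Z$. Lemma~\ref{lem:nb}~(ii) gives the square, which is nondegenerate because $L$ is regular.
\end{proof}

\begin{lemma}\label{lem:parents}
Let $L$ be regular and let $h\in{\rm E}_{2p^2}(L,p)$ with $h(0)\neq 0$. There is an integer $1\leq\mu\leq t$ such that the
parents $\Nb_u(L)$, with $u\cdot u=p^2\mu$ and $h(u)\neq 0$, fall into at least $n^{-10p^2}p^n\lambda(\mu)$ isometry classes.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:many} to $H(x)=h(x)f_{p^2}(x\cdot x)$, with $d=4p^2$. By \eqref{eq:f}, the resulting norm is
$\nu=p^2\mu$ with $1\leq \mu\leq t$, and $\lambda(\nu)=p^n\lambda(\mu)$. We get at least $p^n\lambda(\mu)/(4n^{8p^2+1})$ markings
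$u$ of norm $\nu$ with $h(u)\neq 0$.

Suppose that two of them, $u\neq\pm v$, have isometric parents. Then $p^2\nmid u\cdot v$ by Lemma~\ref{lem:partner}.
By Lemma~\ref{lem:rank}~(ii), each class of parents therefore accounts for at most $2\binom{n+p^2}{p^2}\leq 2n^{p^2}$ of these markings.
\end{proof}

\subsection{The irregular classes}\label{subsect:pre}

Large classes being ignored, Corollary~\ref{cor:short} and the equality $\lambda(t)=2^{O(n)}p^{-n}$ give
\begin{equation}\label{eq:YZ}
|Y|\leq 2^{O(n)}p^{-n}\,\mass,\qquad |Z|\leq 2^{O(n)}p^{-2n}\,\mass.
\end{equation}
We perform four deterministic computations, and check that each costs at most $2^{O(n)}p^{-n}\mass$.
``Representative'' always refers to the output of ${\rm Can}$.

\smallskip
(P1) \emph{List the representatives of $Y$ and $Z$, with their isometry groups.}
Let $L$ be in $Y$, with minimal vector $w$. The lattice $L\cap w^\perp$ has determinant $w\cdot w\leq t$.
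By Proposition~\ref{prop:square} it contains an admissible vector $v$ of $L$, and then $w\in\Red_v(L)$.
So it suffices to apply ${\rm Can}$ to the extensions of the representatives of $\X_{n-1}$ of minimum at most $t$,
and to inspect their parity and short vectors. By Corollary~\ref{cor:short} in rank $n-1$ and \eqref{eq:mass}, the number of
these extensions is at most $2^{O(n)}p^{-n}\mass_{n-1}n^{n/2}\leq 2^{O(n)}p^{-n}\mass$.

\smallskip
(P2) \emph{Apply ${\rm Can}$ to all neighbors of all representatives of $Z$, and store the results.}
This costs at most $2^{O(n)}p^n|Z|$, which is as required by \eqref{eq:YZ}.

\smallskip
(P3) \emph{List the irregular classes, with their isometry groups.}
After (P1) and (P2), it remains to list the degenerate squares $(G,P,P',L)$ with $G$ a representative, and to apply ${\rm Can}$ to $L$.
We find them by sorting the neighbors of $G$ by class and using Lemma~\ref{lem:nb}~(i). It is enough to show that a given
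neighbor $P$ of $G$ in $Y\smallsetminus Z$ is isometric to at most $2^{O(n)}$ neighbors $P'$ of $G$.

For each such $P'$ choose an isometry $\varphi:P'\to P$. Then $\varphi G$ is a neighbor of $P$ lying in $Z$. As $P$ is not in $Z$,
there is an $x\in\varphi G\smallsetminus P$ of norm at most $t$. So $\varphi G=\Nb_{px}(P)$ with $px$ of norm at most $2n$, which leaves
$2^{O(n)}$ choices for $\varphi G$. For each of them there are $|\Or(G)|\leq n^a$ choices for $\varphi$, and $P'=\varphi^{-1}P$.

\smallskip
(P4) \emph{Prepare a fast test for regularity.}
By a \emph{pair} we mean $(P,L)$ with $P$ a representative of $Y\smallsetminus Z$ and $L$ a neighbor of $P$.
We tabulate two kinds of pairs. The first are the $(P,\Nb_v(P))$ with $v\cdot v\leq 2n$. The second are the $(\varphi P',\varphi L)$,
where $L$ is an irregular representative outside $Y$, where $P'$ is a parent of $L$ outside $Z$, and where $\varphi$ is any isometry from $P'$
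onto its representative. This costs $2^{O(n)}$ per irregular class.

For a pair $(P,L)$, the lattice $L$ is in $Y$ if and only if the pair is of the first kind or $L$ contains a nonzero multiple of $w_P$
of norm at most $t$. It is irregular and outside $Y$ if and only if the pair is of the second kind.
So we can now decide in time $\poly$ whether $L$ is regular.

\smallskip
The constants in the bound $2^{O(n)}p^{-n}\mass$ do not depend on $p$. \emph{We fix $p$ so large that this cost is negligible.}

\subsection{The regular classes}\label{subsect:algo}

For $1\leq\mu\leq t$, set
\[
\rho(\mu)=\min\Big(1,\ \frac{n^{13p^2}}{p^n\lambda(\mu)}\Big).
\]
This function is nonincreasing. We repeat the following \emph{round}, with fresh randomness, until it is not abandoned.

\begin{itemize}
\item[(A1)] Declare each class $P$ of $Y\smallsetminus Z$ \emph{active}, independently, with a dyadic probability between
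$\rho(\min P)$ and $2\rho(\min P)$. Call a pair $(P,L)$ \emph{live} if $P$ is active and $L$ is regular. List the live pairs.

\item[(A2)] Run through the nondegenerate squares $(G,P,P',L)$ with $G$ a representative and $P,P'$ active, and through the isometries
$\varphi$ from $P$ onto its representative. If $(\varphi P,\varphi L)$ is live, \emph{attach} to it the lattice $\varphi P'$,
together with an isometry from $\varphi P'$ onto its representative.

\item[(A3)] While some live pair $(P,L)$ has not been crossed out, do the following.
\begin{itemize}
\item[(a)] Build a set $\mathcal{S}$ of active parents of $L$, each given with an isometry onto its representative.
Start from $P$ and the identity. For each new element $P'$, with isometry $\varphi$, add to $\mathcal{S}$ the images under $\varphi^{-1}$
of the lattices attached to $(\varphi P',\varphi L)$. Stop when no new parent appears.

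\item[(b)] Let $U$ be the set of markings $u$ with $\Nb_u(L)\in\mathcal{S}$. These are the nonzero multiples of norm at most $2n$ of the
vectors $pw_{P'}$, for $P'\in\mathcal{S}$. Check by linear algebra that every $h\in{\rm E}_{p^2}(L,p)$ vanishing on $U$ vanishes at $0$.
If this fails, abandon the round.

\item[(c)] For every $P'\in\mathcal{S}$ and every isometry $\varphi$ from $P'$ onto its representative, cross out $(\varphi P',\varphi L)$.
Let $o(L)$ be the number of times this pair equals $(P,L)$. Record $L$ and $o(L)$.
\end{itemize}

\item[(A4)] Add the mass of the irregular classes to the sum of the recorded $1/o(L)$. If the result is $\mass$, output the irregular
representatives with the orders of their groups, and the recorded $L$ with the numbers $o(L)$. Otherwise abandon the round.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:main}}

We first note a closure property of the set $U$ in (A3):
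\begin{equation}\label{eq:closed}
\text{if $u\in U$, and $v$ is a marking with $\Nb_v(L)$ active and $p^2\mid u\cdot v$, then $v\in U$.}
\end{equation}
This is clear if $u$ and $v$ are proportional. Otherwise Lemma~\ref{lem:partner} gives a nondegenerate square $(G,\Nb_u(L),\Nb_v(L),L)$.
Let $\psi$ map $G$ onto its representative, and let $\varphi$ be the isometry stored with $\Nb_u(L)$. Step (A2) treats the image of this square
under $\psi$, with the isometry $\varphi\psi^{-1}$. It therefore attaches $\varphi\Nb_v(L)$ to $(\varphi\Nb_u(L),\varphi L)$, and
$\Nb_v(L)\in\mathcal{S}$.

\begin{lemma}\label{lem:correct}
If a round is not abandoned, its output is correct.
\end{lemma}

\begin{proof}
Suppose that $L$ passes the test (b), and let $\Nb_v(L)$ be any active parent, with $v$ a marking. The function $h(x)=f_{p^2}(x\cdot v)$
is nonzero at $0$, hence at some $u\in U$. By \eqref{eq:f} and \eqref{eq:closed} we get $v\in U$. So $\mathcal{S}$ contains \emph{all} active parents of $L$.

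Let $(P_1,L_1)$ be a live pair and $\varphi:L\to L_1$ an isometry. Then $\varphi^{-1}P_1$ is an active parent of $L$, so it lies in $\mathcal{S}$.
Thus step (c) meets $(P_1,L_1)$ exactly once for each isometry $L\to L_1$. This shows that $o(L)=|\Or(L)|$. It also shows that all live pairs
of the class of $L$ are crossed out, so this class is not recorded again.

The lattices in the output are therefore pairwise non-isometric members of $\G$, given with the correct orders.
By (A4) their mass is that of $\G$, so no class is missing.
\end{proof}

\begin{lemma}\label{lem:success}
A round is abandoned with probability at most $1/2$.
\end{lemma}

\begin{proof}
Consider the following property of the active classes.
\begin{itemize}
\item[$(*)$] For every regular $L$ and every $h\in{\rm E}_{2p^2}(L,p)$ with $h(0)\neq 0$, there is a marking $u$ with $h(u)\neq 0$ and $\Nb_u(L)$ active.
\end{itemize}
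Fix $L$ and $h$, and take $\mu$ as in Lemma~\ref{lem:parents}. The classes given by that lemma have minimum at most $\mu$, so they are independently
active with probability at least $\rho(\mu)$. If $\rho(\mu)=1$ they are all active. Otherwise the probability that none is active is at most
\[
\exp\big(-\rho(\mu)\,n^{-10p^2}p^n\lambda(\mu)\big)=\exp(-n^{3p^2}).
\]
There are at most $n^{O(n^2)}p^{n^{2p^2}}$ choices for a representative $L$ and for $h$. So $(*)$ holds with probability at least $1/2$.

Assume $(*)$, and consider a pair $(P,L)$ treated in (A3), with $P=\Nb_v(L)$ for a marking $v$. Let $v'$ be any marking with $\Nb_{v'}(L)$ active.
Apply $(*)$ to $h(x)=f_{p^2}(x\cdot v)f_{p^2}(x\cdot v')$. We get a marking $u$ with active parent and with $u\cdot v\equiv u\cdot v'\equiv 0\bmod p^2$.
Two applications of \eqref{eq:closed} give $v'\in U$. So $U$ contains all markings with active parent, and the test (b) succeeds by $(*)$.

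Finally, $(*)$ with $h=1$ shows that every regular class occurs in a live pair. Every such class is therefore recorded, once and with the correct order.
So the test (A4) succeeds as well.
\end{proof}

\begin{lemma}\label{lem:cost}
The expected cost of a round is at most $\poly\,\mass$.
\end{lemma}

\begin{proof}
We use \S\ref{subsect:ignore} throughout. By Corollary~\ref{cor:short}, at most $\poly\lambda(\mu)\mass$ classes have minimum $\mu$.
Listing the neighbors of the active representatives and testing their regularity by (P4) thus has expected cost at most
\[
\poly\sum_{\mu\leq t}\lambda(\mu)\,\mass\cdot\rho(\mu)\,p^n\ \leq\ \poly\,\mass.
\]
The random choices in (A1) have negligible cost, by \eqref{eq:YZ}.

For (A2), we scan the table (P2), at negligible cost. For each $G$ we retain the active neighbors $P$ with $w_P\in G$, and sort them by the line
spanned by $w_P$. For each $P,P'$ with distinct lines, we list the common neighbors by Lemma~\ref{lem:nb}~(i). All the required isometries are
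obtained from (P2). The cases with $P\simeq P'$ have negligible cost, by (P3). In the other cases, $P$ and $P'$ are active independently.
If their minima are $\mu$ and $\mu'$, then $G$ has independent vectors of these norms. By Corollary~\ref{cor:short}, the expected cost is at most
\[
\poly\sum_{\mu,\mu'\leq t}\lambda(\mu)\lambda(\mu')\,\mass\cdot p^{2n}\rho(\mu)\rho(\mu')\ \leq\ \poly\,\mass.
\]

Step (A3) treats each class $L$ at most once. While it does so, each live pair of that class is visited at most $|\Or(L)|\leq n^a$ times in (a),
and likewise in (c). The test (b) costs $\poly|\mathcal{S}|$. So (A3) costs at most $\poly$ times the total number of live pairs and attached lattices,
whose expectation we have just bounded.

All denominators in (A4) divide Minkowski's bound, so that step costs $\poly$ per lattice.
\end{proof}

The precomputations of \S\ref{sect:ind} and \S\ref{subsect:pre} have negligible cost. The rounds are independent, and by Lemma~\ref{lem:success}
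the $j$-th one is run with probability at most $2^{1-j}$. By Lemma~\ref{lem:cost}, the total expected cost is at most
$\poly\,\mass\leq\poly\,|\G|$. The exponent is absolute, since $a$ and $p$ are. The output is correct by Lemma~\ref{lem:correct}.
This proves Theorem~\ref{thm:main}. \qed

\end{document}
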